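# Polynomially Many Mutually Unbiased Bases in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A union of two or more orthonormal bases of $\mathbb C^d$ has mutual coherence at least $d^{-1/2}$, with equality exactly when the bases are mutually unbiased. Large families of such bases are known in prime power dimensions and in square dimensions, but the published lower bound valid in all large dimensions is three. We prove that $\mathbb C^d$ contains at least $d^c$ mutually unbiased bases for every $d$, where $c>0$ is an absolute constant. This is the analogue of Wilson's theorem on orthogonal Latin squares that Klappenecker and Rötteler asked for. The proof extends the net construction of Wocjan and Beth by allowing two lines to meet in two inner products whose phases differ by a right angle.

**Index Terms:** Mutual Coherence, Spark, Mutually Unbiased Bases, Latin Squares, Hadamard Matrices.

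## I. Introduction

Uniqueness of sparse representations in a dictionary $\boldsymbol D$ is controlled by its spark $\eta(\boldsymbol D)$, which is usually estimated through its mutual coherence $\mu(\boldsymbol D)$ [1]. If $\boldsymbol D$ is a union of $L\ge2$ orthonormal bases of $\mathbb C^d$, Gribonval and Nielsen [2] showed that
$$\eta(\boldsymbol D)\ge\Big(1+\frac1{L-1}\Big)\frac1{\mu(\boldsymbol D)}.\tag{I.1}$$
Parseval's identity gives $\mu(\boldsymbol D)\ge d^{-1/2}$. Equality means that the bases are *mutually unbiased*: $|\langle u,v\rangle|^2=1/d$ whenever $u$ and $v$ belong to different bases. We ask how many bases such an optimal dictionary can contain.

### A. Background

Let $N(d)$ be the largest number of mutually unbiased bases (MUBs) in $\mathbb C^d$, $d\ge2$. Then $N(d)\le d+1$, with equality for prime powers [3]. Tensor products give $N(d)\ge p^a+1$, where $p^a$ is the smallest prime power in the factorization of $d$ [4]. For $d\equiv2\pmod4$ this yields three bases.

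Wocjan and Beth [5] obtained polynomially many MUBs in all large square dimensions from Latin squares. Shen, Yu, Shen and Li [6] used these bases to show that (I.1) is attained when $L-1$ is a power of two; see also [7]. Recently, Cárdenes Wuttig and Tindall [8] improved the lower bounds in a number of composite dimensions, proving for instance $N(12)\ge5$ and $N(648)\ge10$. A computer-assisted proof of $N(6)=3$ is reported in [9]. We refer to [10] for a survey.

### B. Motivations

The number of mutually orthogonal Latin squares of order $v$ tends to infinity [11], and Wilson [12] proved that it is at least $v^{1/17}-2$ for large $v$. Klappenecker and Rötteler [4, Section 4] asked whether $N(d)\to\infty$, and singled out an analogue of Wilson's theorem as a goal. To our knowledge, no published bound valid for all large $d$ exceeds three.

### C. Observations

Take $L$ orthonormal bases and split each into sets of $n$ vectors, called *lines*. Then mix the vectors on each line by a normalized real Hadamard matrix. Put $K=n^2/d$.

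1. Suppose that between any two lines from different bases exactly one inner product is nonzero, and its squared modulus is $K$. Then the mixed bases are unbiased. The construction of [5] is the case $K=1$. This requires $n^2\mid d$.
2. The conclusion survives if there are two nonzero inner products $z,z'$ with $\operatorname{Re}(z\bar z')=0$ and $|z|^2+|z'|^2=K$, because $|\pm z\pm z'|^2=K$. Now $z$ may vary continuously.
3. To remove the remaining condition $n\mid d$, we leave some vectors of each basis outside the lines. These form the *border*.

### D. Contributions

**Theorem I.1.** *There is an absolute constant $c>0$ such that $N(d)\ge d^c$ for every $d\ge2$.*

Thus $\log N(d)$ has order $\log d$ in all dimensions. Combining the theorem with (I.1) gives the following.

**Corollary I.2.** *For every $d$ and every $2\le L\le d^c$, some union $\boldsymbol D$ of $L$ orthonormal bases of $\mathbb C^d$ has the least possible coherence $\mu(\boldsymbol D)=d^{-1/2}$, and hence $\eta(\boldsymbol D)\ge\frac L{L-1}\sqrt d$.*

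Besides classical facts on primes and Gauss sums, we use three published results.

**(F1)** [12] If $v$ is large and $L\le v^{1/17}$, there is a transversal design $\mathrm{TD}(L,v)$. This is a set of $v^2$ *blocks* in $[v]^L$ on which any two coordinates take each pair of values exactly once.

**(F2)** [13] Real Hadamard matrices of order $4u^4$ exist for all odd $u$. By Sylvester doubling, every even fourth power is the order of one.

**(F3)** [14, Theorem 2] For multiplicative $f:\mathbb N\to[-1,1]$ and $10\le h\le X$, uniformly in $f$,
$$\frac1{h\sqrt X\log2}\sum_{\substack{X\le n_1n_2\le X+h\sqrt X\\ \sqrt X\le n_1\le2\sqrt X}}f(n_1)f(n_2)=\Big(\frac1{\sqrt X}\sum_{\sqrt X\le n\le2\sqrt X}f(n)\Big)^2+O\Big(\frac{\log\log h}{\log h}+\frac1{(\log X)^{1/100}}\Big).$$

Several ideas also come from earlier work. The matrices in Section II-C are orthogonal designs [15], and Lemma II.2 is a form of spectral tetris [16]. Labelling pairs by algebraic equations follows Wilson's approach to block designs [17]. Completing a sparse irregular part inside a rigid algebraic structure is in the spirit of Keevash's absorption method [18].

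### E. Flowchart

The construction has the following shape.
$$\left.\begin{array}{r}\text{small systems}\to\text{labelled completion}\to\text{placement on a net}\\ d\to\text{parameters}\to\text{border}\end{array}\right\}\to\text{Hadamard mixing}\to\text{MUBs}.$$
The number $L$ will be a power of $d$. Every loss must therefore be polynomial in $L$, and the dimension of the modules underlying the net must be independent of $L$.

### F. Outline

Section II builds three families of small systems of bases. Section III uses them to complete prescribed inner products. Section IV constructs the net, and Section V the border. Section VI proves Theorem I.1. Section VII gives two examples, and Section VIII concludes.

## II. Three Families of Systems

In Sections II and III, let $L\ge5$, let $q$ be the power of two with $L\le q<2L$, let $m$ be a power of two, and assume
$$s=q^{-2},\qquad s<K\le s+s/m.\tag{II.1}$$

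A *system* is a list of $L$ orthonormal bases of one space. The vectors of the $j$th basis are the *vertices of direction $j$*. A *pair*, without qualification, means a pair of distinct directions. An *edge* consists of two nonorthogonal vertices $u,v$ of directions $j<k$. Its *value* is $\langle u,v\rangle$, **always taken up to sign**, and its *mass* is $|\langle u,v\rangle|^2$. The edges from a vertex to any one other direction have total mass $1$.

For $0<|z|^2<K$ put $z^\star=iz\sqrt{K/|z|^2-1}$. On values, $\star$ is an involution that commutes with conjugation. A *crossing* is either one edge of mass $K$, or two edges with values $z$ and $z^\star$. A multiset of values is *symmetric* if it is invariant under conjugation. Real and imaginary values are their own conjugates.

### A. Flat systems

Give each direction $j$ its own parallel class of affine lines in $\mathbb F_q^2$. Let $W_j$ be the basis of $\mathbb R[\mathbb F_q^2]$ formed by the normalized additive characters of these affine lines. As in [5], the $W_j$ are real MUBs. We call them the *flat system*. All its edges have value $\sqrt s$.

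Let $W_0$ be the standard basis and $W_\infty$ the basis of normalized characters of $\mathbb F_q^2$. These two are mutually unbiased. Each vector of $W_0$ or $W_\infty$ has inner product $\pm q^{-1/2}$ with exactly $q$ vectors of $W_j$, and is orthogonal to the rest.

### B. Marked systems

Put $w=4q^2$. The preceding construction over $\mathbb F_{2q}$ gives real MUBs $(o_{j,a})_{a\le w}$ of $\mathbb R^w$. Suppose that vertices $v_{j,1},\dots,v_{j,w}$ have been selected in each direction of a system. To *spread* them over a finite set $T$, add the summand $\mathbb C^w\otimes\mathbf 1^\perp$ to the space, where $\mathbf 1^\perp\subset\mathbb C^T$, and replace the selected vertices by
$$v_{j,a,A}=|T|^{-1/2}v_{j,a}\ \oplus\ o_{j,a}\otimes\big(e_A-\mathbf 1/|T|\big),\qquad A\in T.\tag{II.2}$$
The result is a system, because
$$\langle v_{j,a,A},v_{k,a',A'}\rangle=\frac{\langle v_{j,a},v_{k,a'}\rangle}{|T|}+\langle o_{j,a},o_{k,a'}\rangle\Big(\delta_{AA'}-\frac1{|T|}\Big).\tag{II.3}$$

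**Lemma II.1.** *Let $M\ge q^2$ be an integer, let $|z|\le1$, and fix a pair. There is a system of dimension $1+wM$ with a marked edge of value $z$ on this pair, absent if $z=0$, with the following properties.*

1. *The unmarked edges have mass at most $s$. On each pair, their values have multiplicities divisible by $M$.*
2. *The system is obtained from a real one by multiplying one end of the marked edge by a phase. Either end may be used.*

*Proof.* Choose unit vectors $u_1,\dots,u_L\in\mathbb R^{1+w}$ that are orthogonal, except for inner product $|z|$ on the given pair. Extend each to an orthonormal basis, and spread the other $w$ vertices over a set of size $M$. By (II.2) and (II.3), the unmarked edges come in groups of $M$ or $M(M-1)$ with equal values. Their moduli are at most $\max\{M^{-1/2},\,M^{-1}+(2q)^{-1}\}\le1/q$. Finally insert the phase. ∎

### C. Stars

Let $J$ be a set of one or two directions, and let $z_0,\dots,z_6\in\mathbb C$ satisfy
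$$m|z_0|^2+|z_1|^2+\dots+|z_6|^2=4s.\tag{II.4}$$
Write $H_a$ for the Sylvester Hadamard matrix of order $a$. Put $U_0=(0)$ and, for $1\le l\le6$,
$$U_l=\begin{pmatrix}U_{l-1}&z_lI\\-\bar z_lI&U_{l-1}^*\end{pmatrix},\qquad U=\sqrt q\begin{pmatrix}U_6\otimes I_m&z_0I\otimes H_m\\-\bar z_0I\otimes H_m&U_6^*\otimes I_m\end{pmatrix}\otimes H_{q/4}.$$
By induction $U_lU_l^*=(|z_1|^2+\dots+|z_l|^2)I$, so $U$ is unitary by (II.4).

The *$J$-star* has basis $U\otimes W_0$ in the first direction of $J$, basis $U\otimes W_\infty$ in the second if there is one, and basis $I\otimes W_k$ for $k\notin J$. Its dimension is $\Delta=32mq^3$. Put $B=\Delta q^2/4$, so that $4Bs=\Delta$. A pair is *cut* if exactly one of its directions lies in $J$. The edges can be read off from the tensor product.

- On a cut pair, *slot* $l\ge1$ gives $B$ edges, half of value $z_l$ and half of value $\bar z_l$. Slot $0$ gives $mB$ edges in the same way. A slot of value zero gives none.
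- View $U$ as a $128\times128$ block matrix. Each slot occupies $128$ blocks. The edges arising from one block, on all cut pairs, form a *sheet*. A sheet consists of all edges between two disjoint sets of vertices. For fixed $J$, the sheets of slots $1,\dots,6$ are canonically isomorphic graphs.
- An uncut pair has $4B$ edges, all of value $\sqrt s$. The edges on uncut pairs split into vertex-disjoint *clusters*, one for each column index of $U$. A cluster has at most $L^2q^4$ edges.

**Lemma II.2.** *Consider several $J$-stars for which only $z_0,z_1$ have been chosen, with $m|z_0|^2+|z_1|^2\le K$ in each. Let $yK$ be the sum of their capacities $4s-m|z_0|^2-|z_1|^2$. Slots $2,\dots,6$ can be filled so that their edges form $\lfloor y\rfloor B$ crossings on each cut pair, apart from one leftover slot of real value and mass less than $K$. There is no leftover if $y$ is an integer. Crossings with two edges match whole sheets by the canonical isomorphism.*

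*Proof.* Lay intervals whose lengths are the capacities end to end. Cover them by consecutive segments of length $K$, the last possibly incomplete. The capacities lie in $[K,4K]$, so each interval contains at most five pieces and each segment is divided at most once. Give an undivided complete segment the value $\sqrt K$. Give pieces of lengths $x$ and $K-x$ the values $\sqrt x$ and $i\sqrt{K-x}$. The incomplete segment is the leftover. ∎

## III. Completion

Let $Z$ be a ring of residues modulo an integer whose prime factors exceed $2L$. A $Z$-valued labelling of the edges of a system has *rank at most $R$* if there are functions $\theta,f_l,g_l$ on the vertices such that the edge joining $u,v$, of directions $j,k$, has label
$$\frac{\theta(u)-\theta(v)}{j-k}+\sum_{l=1}^R\big(f_l(u)g_l(v)+f_l(v)g_l(u)\big).\tag{III.1}$$
Adding a constant to all labels raises the rank by at most one. So does adding $f(u)g(v)$ only on the edges with $u\in X$, $v\in X'$, where $X,X'$ are disjoint vertex sets. In particular, changing one label costs at most one, and adding $f(u)+g(v)$ on $X\times X'$ costs at most two.

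Vertices will also receive *classes* from a finite set $Y$. A *site* is a pair together with a class for each of its two directions. Every edge then lies at a site.

**Proposition III.1.** *There are absolute constants $R,C$ with the following property. Assume that $q^2$ divides $|Y|$, that $\mathrm{TD}(L,|Y|)$ and $\mathrm{TD}(L,|Y|/q^2)$ exist, and that $\nu\ge m\ge10|Y|^2L^5q^4$. Let $\mathcal U$ be a coset of a subgroup of $Z$ with $|\mathcal U|\ge\nu^C$. Let $\mathcal R\subset Z$ differ from $\mathcal U$ in at most $\nu$ elements, and put $E=|\mathcal R|$.*

*Prescribe at most $\nu$ edges, each specified by a site, a label in $\mathcal R$ and a value of mass less than $K$. Assume that labels at the same site are distinct, and that there is a number $\mu$ with $EK-\mu\in\mathbb Z$ such that, on every pair:*

1. *the prescribed values form a symmetric multiset;*
2. *the $Y\times Y$ matrix of prescribed masses has all row and column sums equal to $|Y|\mu$.*

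*Then there are systems, with classes and with labellings of rank at most $R$ taking values in $\mathcal R$, such that the prescribed and new edges with any given site and label in $\mathcal R$ form exactly one crossing. Each class receives $|Y|(EK-\mu)$ vertices in each direction.*

*Proof.* Call a quantity *small* if it is $\nu^{O(1)}$, with an absolute exponent independent of $C$. We choose $C$ last. Identify $Y$ with a cyclic group and fix a $\mathrm{TD}(L,|Y|)$ containing the zero block. To *translate* a system by a block, add the block's $j$th entry to the classes in direction $j$. The $|Y|^2$ translates of a system together put the same integer mass, its dimension, at every site.

**Step 1: symmetry at each site.** For each prescribed edge of value $z$ whose classes are not both $0$, add a system from Lemma II.1, with $M=q^2$, whose marked edge has value $\bar z$ at the same site. Give all its other vertices class $0$.

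If one end of the marked edge has class $0$, put the phase there. All nonreal unmarked edges then have classes $(0,0)$. Otherwise, each nonreal unmarked edge has one end of class $0$, and we treat it by the case just described.

Now add the complex conjugate of each of these systems, with all classes equal to $0$. Every site with classes other than $(0,0)$ carries a symmetric multiset, and so does every pair as a whole. Hence the remaining sites do too. Finally, for each system added, add the nonzero translates of its real version. The mass at every site has increased by the same integer.

**Step 2: equal masses.** Fix a pair $j<k$ and classes $a,a'\ne0$. In $\mathbb R^2$, use the standard basis in all directions except $j$, where it is rotated by $\pi/4$. Tensor with the flat system. Give the two halves of direction $j$ classes $a,0$, the two halves of direction $k$ classes $a',0$, and all other vertices class $0$.

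Changing the angle adds $x(e_a-e_0)(e_{a'}-e_0)^T$ to the mass matrix of this pair, for any $|x|\le q^2/2$. It changes no other mass matrix. A matrix with zero row and column sums is a combination of these rank-one matrices, with its own entries as coefficients.

Add $\nu$ copies of all translates of these systems, and adjust the angles in the untranslated copies. By hypothesis 2, we can give every site the same mass $\mu'$, with $EK-\mu'\in\mathbb Z$. Call the edges present so far *given*. Their number is small.

In Steps 3–5 we work separately on each block of the design, giving all new vertices of direction $j$ the block's $j$th entry as their class. Each site belongs to exactly one block.

**Step 3: the bulk.** For each $j$, add $n_1$ stars with $J=\{j\}$, $z_0=i\sqrt{K-s}$ and $z_1=0$. Fill them by Lemma II.2, identically for all $j$ and all blocks. Each pair receives
$$E_1=2n_1mB$$
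*light* edges of value $(\sqrt s)^\star$, and a number $E_2\le8n_1B$ of crossings. The edges of the leftover slots are real and their number is small; we count them as given.

Choose $n_1$ maximal subject to $E-E_1-E_2\ge\nu^{C'}$, where $C'$ is a sufficiently large absolute constant. Then $E-E_1-E_2$ is small.

**Step 4: divisibility.** Put $\Lambda=4(L-2)(L-4)$, and use Lemma II.1 with $M=\Lambda B$. Match every given edge, of value $z$, with a marked edge of value $z^\star$. Use conjugate systems for distinct conjugate values.

Add further marked edges of value $\sqrt K$, each forming a crossing, until on every pair
$$\#\{\text{crossings containing a marked edge of this step}\}\equiv E-E_1-E_2\pmod{\Lambda B}.\tag{III.2}$$
These systems have dimension $1$ modulo $2(L-2)\Delta$. By adding systems with $z=0$, we can therefore make their total dimension $D_*$ the same on all blocks, with
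$$n_2=\frac{EK-\mu'-D_*-2\Delta n_1-sE_1}{2(L-2)\Delta}\tag{III.3}$$
an integer. Here $sE_1=n_1m\Delta/2$ is an integer.

The number of systems used is $\nu^{O(1)}$, independently of $C'$. The numerator of (III.3) equals $K(E-E_1-E_2)$ minus $\mu'+D_*$ and the leftover mass. Thus $n_2$ is small, but by the choice of $C'$ it exceeds any fixed power of $\nu$ required in Step 5.

**Step 5: absorbing the unmarked edges.** Let $\boldsymbol A$ be the matrix indexed by pairs, with $\boldsymbol A_{e,J}=1$ if $J$ cuts $e$ and $0$ otherwise. It is the adjacency matrix of the triangular graph, with eigenvalues $2(L-2)$, $L-4$ and $-2$. Its minimal polynomial shows that $\Lambda\boldsymbol A^{-1}$ has integer entries of size $O(L^2)$.

For each two-element set $J$, add $n_2$ stars with $z_0=0$. On a pair $e$, the unmarked edges of Step 4 split into groups of $\Lambda B$ edges, half of some value $z$ and half of value $\bar z$. For each group let $\boldsymbol c=\Lambda\boldsymbol A^{-1}\mathbf 1_e$. From the $J$-stars, *request* $c_J$ slots of value $z^\star$ if $c_J>0$, and $-c_J$ slots of value $z$ otherwise. Since $\boldsymbol A\boldsymbol c=\Lambda\mathbf 1_e$, the group and the requested edges can be matched into crossings on every pair.

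We meet each request in a way that leaves the labels of its edges unconstrained. A slot has $B'=2(L-2)B$ edges in all. Number them lexicographically by sheet, end in $J$, and other end. For a request of value $x$, take $B'$ slots of value $x$ and $B'-1$ *mirror* slots of value $x^\star$, each as slot $1$ of its own star. Match edge $l$ of mirror $a$ with edge $l$ of slot $a$ if $l>a$, and with edge $l$ of slot $a+1$ otherwise. Exactly edge $a$ of slot $a$ remains, for each $a$. These *free* edges have the pairs and values of one whole slot, and we use them for the request. There are enough stars, by the choice of $C'$. Set $z_1=0$ in the others.

Next, split $Y$ into groups of $q^2$ classes. Put a flat system on each block of a $\mathrm{TD}(L,|Y|/q^2)$ on these groups, with one vertex per class in each direction. This *layer* has exactly one edge at every site. Add
$$E_1-4B\Big((L-2)n_1+\big(\tbinom L2-2(L-2)\big)n_2\Big)$$
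layers, a positive number. At each site, the layers and clusters then contain exactly $E_1$ edges, all of value $\sqrt s$. They will be matched with the light edges. By (III.3), the total mass at each site, including the slots not yet filled, is
$$\mu'+D_*+2\Delta n_1+2(L-2)\Delta n_2+sE_1=EK.$$

Let $y_JK$ be the total capacity of the $J$-stars with $|J|=2$. All other edges have been allotted to crossings. Hence $B(\boldsymbol A\boldsymbol y)_e$ equals $E$ minus the number of crossings allotted on $e$. The counts arising from requests and mirrors form a vector in the lattice $B\boldsymbol A\mathbb Z^{\binom L2}$. This lattice contains all vectors divisible by $\Lambda B$. By (III.2), $\boldsymbol y$ is therefore an integer vector, and Lemma II.2 fills the remaining slots with no leftover.

Each site now has $E$ crossings. Call the $E_1$ crossings with light edges, and the $E_2$ crossings of Step 3, *regular*. The number of other crossings is small.

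**Step 6: labels of regular crossings.** Write $\mathcal U=\zeta_0+Z'$. The group $Z'$ is cyclic, so after choosing a generator we may speak of intervals in $\mathcal U$.

Consider a sheet of a $\{j\}$-star. The neighbours in direction $k$ of a vertex $u$ of direction $j$ are enumerated by their character in $W_k$ and their indices in the Hadamard factors. Consequently, there is a function $f(u)+g(v)$ that, for every $k$, maps the sheet's edges on the pair $\{j,k\}$ bijectively onto any chosen interval of the right length.

For each sheet outside the leftover slot, choose two such intervals. Use the first when $k>j$ and the second when $k<j$. Use the same intervals and functions for all $j$, for all blocks, and for matched sheets. On a pair $j<k$, the $\{j\}$-star covers the first interval and the $\{k\}$-star covers the second.

The intervals have total length $E_1+E_2$, and each has length at most $mB$. By the choice of $C'$, they can be placed disjointly in $\mathcal U\cap\mathcal R$, avoiding the prescribed labels. Give the layers distinct constant labels among the $E_1$ labels of light edges, and let $\mathcal F$ be the set of these labels.

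On each cluster, choose $\theta$ with values in $Z'$ so that the quotients $(\theta(u)-\theta(v))/(j-k)$ are all distinct. A random choice works. Then shift the clusters one at a time, so that all cluster labels, over all blocks, are distinct elements of $\mathcal F$. Since $Bn_1\le E/(2m)$, at most $3|Y|^2L^3E/m$ elements of $\mathcal U$ are unavailable at any time. A cluster has at most $L^2q^4$ edges, so fewer than $|\mathcal U|$ shifts are excluded.

Each cluster edge now has the same site and label as one layer edge. Move these layer edges to the light labels outside $\mathcal F$. The numbers agree at every site, and at most one edge of each flat system is moved. At each site, every label in the intervals now carries one regular crossing.

These labellings have bounded rank. The shifts cost one term of (III.1) for the directions in $J$ and one for the other directions. On cut pairs with fixed $j\in J$, the term involving $\theta$ is a sum of two products $f(u)g(v)$, so it can be cancelled there at bounded cost. A star has at most $7\cdot128$ sheets.

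**Step 7: the remaining labels.** A crossing with a prescribed edge takes that edge's label. Label one edge in each other irregular crossing as follows, using independent uniform random values in $Z'$.

- On the systems of Steps 1 and 2, and on the unmarked edges of Step 4, use $\zeta_0+(\theta(u)-\theta(v))/(j-k)$.
- Use $\zeta_0+f(u)+g(v)$, with new functions for each sheet, on leftover slots and mirrors. Do the same on the slots filled at the end of Step 5, taking only one of each two matched slots.
- Give a new uniform label in $\mathcal U$ to each crossing consisting of two free edges or of one marked edge.

Copy each label to the other edge of its crossing. A marked edge costs rank one. A slot containing a free edge copies from at most two mirrors; by the lexicographic numbering, each of its sheets splits into at most five rectangles $X\times X'$ on which one formula applies. All ranks remain bounded.

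Any two of the randomly labelled crossings have independent uniform labels in $\mathcal U$. Their number is small, and so is the complement of the intervals in $\mathcal U$. Also, a label occurs on only a small number of regular edges, and each system has a small number of edges. For large $C$, a union bound therefore gives a choice in which the random labels are distinct, lie in the intervals, and no two of them occur on regular edges of one system.

Whenever an irregular crossing shares its site and label with a regular one, move the regular crossing to an unused label of $\mathcal R$ at that site. There are exactly enough labels, since each site has $E$ crossings. At most two edges of any system are moved, so the ranks are bounded by an absolute constant $R$.

Finally, the new edges from a class to another direction have total mass $|Y|(EK-\mu)$. This equals the number of new vertices in the class. ∎

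From now on $R$ is fixed, and we take it to be even.

## IV. Nets

### A. One factor

Let $\ell$ be a positive integer whose prime factors exceed $2L$. Put $V=(\mathbb Z/\ell)^{3R}\times(\mathbb Z/\ell)^{3R}$, with quadratic form $Q(a,a')=a\cdot a'$ and polar form $[A,y]=Q(A+y)-Q(A)-Q(y)$. In a *labelled* factor, $\ell$ is prime and $Z=\mathbb Z/\ell$. In a *plain* factor, $Z$ is the zero ring.

Put $G=V\times V\times Z$ and $T=V\times Z$. For $g=(x,y,\tau)\in G$ and elements $p=(A,\theta)$, $p'=(A',\theta')$ of $T$, define
$$\pi_j(g,p)=\big(A+x+jy,\ \theta+\tau+[A,y]+jQ(y)\big),\qquad \lambda_{jk}(p,p')=\frac{\theta-\theta'}{j-k}-\frac{Q(A-A')}{(j-k)^2}\in Z.$$

**Lemma IV.1.**

1. *The map $g\mapsto\pi_j(g,p)$ takes every value $|V|$ times. For $j\ne k$, the map $g\mapsto(\pi_j(g,p),\pi_k(g,p'))$ is a bijection onto the level set of $\lambda_{jk}$ containing $(p,p')$.*
2. *Every labelling of rank at most $R$ has the form $\lambda_{jk}(p_u,p_v)$ for suitable $p_u\in T$.*
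3. *There are MUBs $\mathcal B_1,\dots,\mathcal B_L$ of $\mathbb C[G]$ whose vectors have constant modulus on their supports. Each support is mapped bijectively onto $T$ by every $\pi_k(\cdot,p)$. The multiset of all entries of each $\mathcal B_j$ is invariant under conjugation.*

*Proof.* 1) The first claim is immediate. Applying $g$ adds $[A-A',y]+(j-k)Q(y)$ to both $\theta-\theta'$ and $Q(A-A')/(j-k)$, so $\lambda_{jk}$ is preserved. The two images determine $x,y$ and then $\tau$. A level set has $|T|^2/|Z|=|G|$ elements.

2) For $u$ of direction $j$, take $p_u=(A_u,\theta(u))$, where
$$A_u=\Big(\big(f_l(u)(1,j,j^2)\big)_{l\le R},\ \big(g_l(u)(j^2,-2j,1)\big)_{l\le R}\Big).$$
Then $Q(A_u)=0$ and $[A_u,A_v]=(j-k)^2\sum_l(f_l(u)g_l(v)+f_l(v)g_l(u))$, which gives (III.1).

3) For $a,\xi\in V$ and $\eta\in Z$, take the vector
$$\beta(x,y,\tau)=|T|^{-1/2}\,\mathbf 1_{x=a+jy}\,\exp\big(2\pi i(\xi\cdot y+j\tau^2+\eta\tau)/\ell\big),$$
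with $\tau=\eta=0$ in a plain factor. These vectors form an orthonormal basis $\mathcal B_j$. Two supports from different directions share exactly one $(x,y)$. The sum over $\tau$ has modulus $|Z|^{1/2}$, being a Gauss sum in the labelled case. So the inner product has modulus $|G|^{-1/2}$.

The support property holds because $j+k$ is invertible. For fixed $\tau\ne0$, varying $\eta$ gives all $\ell$th roots of unity. For $\tau=0$, conjugation replaces $\xi$ by $-\xi$. ∎

### B. Parameters

Choose absolute integers $C_1,\dots,C_5$, each sufficiently large in terms of $R$, $C$ and its predecessors. Let $d$ be large, and put
$$P=\lfloor d^{1/C_5}\rfloor,\qquad L=\lfloor P^{1/5}\rfloor,\qquad b=\big(qP(P+1)\big)^{4C_1}.$$
Let $m$ be the power of two in $[P^{C_2},2P^{C_2})$. Take $C_4$ labelled factors, with distinct primes in $(P,2P]$. Let $Z$ now denote the product of their label rings. Choose a fourth power $D$ with
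$$s+s/(2m)\le D/|Z|\le s+s/m.$$
This is possible because $C_4$ is large.

**Lemma IV.2.** *There is an integer $F$, with all prime factors greater than $2L$ and all prime power divisors at most $P$, such that $H=|Z|^{12R+1}F^{12R}$ satisfies $2P^5\le d/H-b^2D\le4P^5$.*

*Proof.* Define $X$ by $|Z|^{12R+1}X^{12R}(b^2D+4P^5)=d$. Since $C_5$ is large, the inequalities hold for every $F\in[X,X+X^{3/4}]$. Moreover, $\log X/\log P$ is large and bounded.

Let $f$ be the indicator of the squarefree integers with all prime factors in $(P^{1/4},P^{1/2}]$. Its mean on $[\sqrt X,2\sqrt X]$ is bounded below by a positive constant. Indeed, count products of $\lfloor3\log\sqrt X/\log P\rfloor$ primes with exponents near $1/3$ to base $P$. Apply the prime number theorem to the last prime and Mertens' theorem to the others.

Now (F3), with $h=X^{1/4}$, gives $F=n_1n_2$ in the required interval with $f(n_1)=f(n_2)=1$. ∎

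Take one plain factor for each prime power in the factorization of $F$. There are boundedly many factors in all. Number them $0,1,\dots$, and append trivial plain factors, with $\ell=1$, up to index $P$. Let $G,T,V$ denote the products over all factors. Subscripts $S$ and $-S$ denote products over a set $S$ of indices and over its complement. Then $|G|=H$, and the numbers $|G_i|\le(2P)^{12R+1}$ are pairwise coprime. Put
$$n=bD|V|,\qquad r=d-bn|T|=d-b^2DH,\qquad\rho=r/d,\qquad K=n^2/d=(1-\rho)D/|Z|.$$
Since $\rho\le4P^5/(b^2D)$, condition (II.1) holds. The number $n$ is an even fourth power.

### C. Lines and packets

The *lines* of each direction are the elements of $[b]\times T$. The *$S$-class* of a line is its projection to $Y_S=[b]\times T_S$. Two lines of directions $j,k$ have a label $\lambda_{jk}\in Z$, computed factor by factor.

On a given pair, an *$S$-cell* consists of all couples of lines with given $S$-classes and given projection of the label to $Z_{-S}$. An *$S$-packet* is a set of edges of equal value, one on each couple of lines in an $S$-cell. It has a site, a value, and a label in $Z_{-S}$. By its mass we mean the mass of one of its edges.

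Suppose that a system has classes in $Y_S$ and a labelling in $Z_{-S}$ of rank at most $R$. To *develop* it, tensor with $\mathbb C[G_{-S}]$ and put $u\otimes e_g$ on the line $(\text{class of }u,\pi_j(g,p_u))$. By Lemma IV.1, every edge becomes an $S$-packet with the same site, value and label. Every vertex contributes $|V_{-S}|$ vertices to each line of its class.

## V. The Border

A *type* is a set $S$ of one or two indices containing the index of a nontrivial factor.

**Proposition V.1.** *There is a system whose basis in each direction consists of $r$ border vectors and of inner vertices assigned to lines, with the following properties.*

1. *Any two border vectors of different directions are joined by an edge of mass $1/d$.*
2. *A border vector has exactly one edge to each line of every other direction, of mass $n/d$.*
3. *All lines receive the same number of vertices, a multiple of $b|V|$.*
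4. *The edges between inner vertices split into at most $P^{C_2}$ packets of mass at most $s$, each an $S$-packet for some type $S$. Packets of the same type and site have distinct labels. Labels of packets of different types have disjoint preimages in $Z$.*
5. *For each type $S$ and each pair, the values of the $S$-packets form a symmetric multiset. In either direction of the pair, their total mass at a class $(o,A)\in Y_S$ is independent of $A$.*

*Proof.* **Step 1: a Gram operator.** For each nontrivial factor $i$, choose the least $r_i\ge P^2(P+1)^2$ with $r_i|G_{-i}|\equiv r\pmod{|G_i|}$. Then $r-\sum r_i|G_{-i}|$ is a nonnegative multiple of $H$, which we absorb into $r_0$. Each $r_i$ is a sum of numbers $P^2$ and $(P+1)^2$. Hence
$$r=\sum_\kappa p_\kappa^2\,|G_{-i(\kappa)}|,\qquad p_\kappa\in\{P,P+1\},$$
with $P^{O(R)}$ terms. Let $\rho_y d$ be the sum of the terms with $i(\kappa)=y$. Define
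$$\Sigma_j=\bigoplus_\kappa\mathbb C[(\mathbb Z/p_\kappa)^2]\otimes\mathbb C[G_{-i(\kappa)}],\qquad\Sigma=\bigoplus_j\Sigma_j.$$
The *border basis* of $\Sigma_j$ consists of the products of a normalized character with vectors of $\mathcal B_j$, one from each factor present.

Fix $\kappa$, and write $i=i(\kappa)$ and $p=p_\kappa$. Each point of $(\mathbb Z/p)^2$ lies in exactly two of the following cosets, where $0\le y<p$:

- the *singletons* $\{(y,0)\}$, of type $\{i,y\}$;
- the *columns* $\{y\}\times\mathbb Z/p$, of type $\{i,y\}$;
- the *rows* $\mathbb Z/p\times\{x\}$ with $x\ne0$, of type $\{i\}$.

An *atom* of type $S$ is a tuple $\sigma=(j,\kappa,\mathcal C,\chi,\beta)$. Here $\mathcal C$ is one of these cosets, of type $S$; $\chi$ is a normalized character on $\mathcal C$; and $\beta$ is a vector of $\mathcal B_j$ in $\mathbb C[G_{S\setminus\{i\}}]$, with $\beta=1$ if $|S|=1$. We identify $\sigma$ with the isometry $\xi\mapsto\chi\otimes\beta\otimes\xi$ from $\mathbb C[G_{-S}]$ into $\Sigma$. There are $P^{O(R)}$ atoms.

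A *probe* is a linear combination of atoms of one type. To conjugate a probe, conjugate its coefficients and characters, but keep each $\beta$.

Define
$$\mathcal G=I+\sum_S\sqrt{|G_{-S}|/d}\ \sum_{\sigma,\sigma'}p_\kappa p_{\kappa'}\,\sigma\sigma'^*.$$
The inner sum runs over singleton atoms of type $S$, of different directions, with $\{i(\kappa),i(\kappa')\}=S$. Since $H/d\le1/(b^2D)$, we have $\|\mathcal G-I\|\le P^{O(R)}/(b\sqrt D)<1$. For border basis vectors $\xi,\xi'$ of different directions, exactly one term contributes to $\langle\mathcal G\xi,\xi'\rangle$. Lemma IV.1 gives
$$|\langle\mathcal G\xi,\xi'\rangle|^2=1/d.\tag{V.1}$$

**Step 2: flat probes.** Let $\Pi_k$ be the projection onto $\Sigma_k$. The operator $\Gamma_k=\mathcal G-\mathcal G\Pi_k\mathcal G$ vanishes on $\Sigma_k$. In the other directions, it is the identity away from the singletons. Its diagonal entry at a singleton atom over $(y,0)$ is $1-p^2\rho_y$. Put
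$$\alpha_y=\frac{1+\rho}2-p^2\rho_y,\qquad\alpha_y'=\frac{p(1-\rho)/2-\alpha_y}{p-1}.$$
Assign to column $y$ the diagonal operator with entry $\alpha_y$ at $(y,0)$ and $\alpha'_y$ elsewhere. Assign to each row the diagonal operator with entries $1-\alpha'_y$. All these diagonals have mean $(1-\rho)/2$, since $\sum_y\rho_y=\rho$. What remains of $\Gamma_k$ is supported on singletons and has diagonal $(1-\rho)/2$.

Expanding in characters, we obtain
$$\Gamma_k=\sum_{\sigma,\sigma'}\gamma_{\sigma\sigma'}\,\sigma\sigma'^*,\qquad\gamma_{\sigma\sigma}=\frac{1-\rho}2,\qquad\gamma_{\bar\sigma\bar\sigma'}=\overline{\gamma_{\sigma\sigma'}},$$
where the sum is over atoms of directions other than $k$. The off-diagonal coefficients have modulus at most $P^{O(R)}/(b\sqrt D)\le1/b$. They join either singleton atoms of the same type, or atoms differing only in $\chi$.

Put $t_\sigma^2=(1-\rho)p^2/(b|\mathcal C|)$. For each unordered couple $\sigma\ne\sigma'$ with a nonzero coefficient, write
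$$\gamma_{\sigma\sigma'}=2t_\sigma t_{\sigma'}(\omega_1+\omega_2),\qquad|\omega_1|=|\omega_2|=1.$$
Take the two probes $\omega_at_\sigma\sigma+t_{\sigma'}\sigma'$ and their conjugates. For columns, make these choices independently of $\beta$. Then add probes $t_\sigma\sigma$ until each $\sigma$ occurs in exactly $b|\mathcal C|/(2p^2)$ probes. This is possible because $C_1$ is large. The resulting list $\mathcal L_k$ is closed under conjugation and satisfies $\sum_{v\in\mathcal L_k}vv^*=\Gamma_k$.

We next give each probe $v\in\mathcal L_k$ a number $o(v)\in[b]$. Give the two-term probes distinct numbers. For each $(j,\kappa)$, partition $[b]$ into sets $O_{\mathcal C}$ of sizes $b|\mathcal C|/(2p^2)$, so that $O_{\mathcal C}$ contains the numbers of the two-term probes involving $(j,\kappa,\mathcal C)$. Number the one-term probes so that the probes containing each atom use its set $O_{\mathcal C}$ exactly once.

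A border basis vector $\xi$ meets exactly one atom on each coset of its summand. Thus, if its direction is not $k$, then for each $o\in[b]$ exactly one $v\in\mathcal L_k$ with $o(v)=o$ has $v^*\xi\ne0$. For that probe,
$$v^*\xi\text{ is a multiple of a product of vectors of the bases }\mathcal B_j,\qquad\|v^*\xi\|^2=\frac{1-\rho}b=\frac{n|T|}d.\tag{V.2}$$

**Step 3: orthonormal bases.** Decompose $\Sigma_k$ orthogonally by isometric probes $e$ of two kinds: its singleton atoms, and the probes of type $\{i(\kappa)\}$ supported at one point $(y,x)$ with $x\ne0$. The *coordinates of list $k$* are the probes $\mathcal Ge$ and the members of $\mathcal L_k$. Put
$$\mathcal H_k=\bigoplus_v\mathbb C[G_{-S(v)}],\qquad\Xi_k:\Sigma\to\mathcal H_k,\qquad\Xi_k\xi=(v^*\xi)_v,$$
where $v$ runs over these coordinates and $S(v)$ is its type. Then $\Xi_k^*\Xi_k=\mathcal G$. Also, $\Xi_k$ maps $\Sigma_k$ isometrically onto the summands indexed by the probes $\mathcal Ge$.

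On $\bigoplus_l\mathcal H_l$, the operator
$$\Omega_k=I-(\Xi_k-\Xi_1)\mathcal G^{-1}(\Xi_k-\Xi_1)^*$$
is a unitary involution with $\Omega_k\Xi_k=\Xi_1$. In direction $k$, take as border vectors the images under $\Xi_1$ of the border basis of $\Sigma_k$. Complete them by the vectors $\Omega_ke_{v,g}$, with $g\in G_{-S(v)}$. Here $v$ runs over the coordinates of all lists, except the probes $\mathcal Ge$ of list $k$. Property 1 follows from (V.1).

The $(v,v')$ block of $\Omega_j\Omega_k$ is $\delta_{vv'}I$ plus an integer multiple of $v^*\mathcal G^{-1}v'$. The integer depends only on $j,k$ and the two lists. The operator $\mathcal G^{-1}$ acts by a real matrix on the singleton atoms of each type, and is the identity away from the singletons. So there are only two kinds of nonzero blocks.

- For equal types, the block is scalar. Conjugating both probes conjugates the scalar.
- For different types, one probe has type $\{i\}$, and the other is a column probe of type $\{i,y\}$ with a single vector $\beta$. The block is a scalar multiple of $\xi\mapsto\beta\otimes\xi$ or of its adjoint. The scalar does not depend on $\beta$, and conjugating both probes conjugates it.

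**Step 4: placement.** Add dummy coordinates on which all $\Omega_k$ act as the identity. Use enough to arrange the following for each type $S$.

- The number of type-$S$ coordinates in a direction, which is the same in all directions, is divisible by $wb^2|V_S|$.
- In direction $k$, the numbering $o(v)$ of $\mathcal L_k$ extends to these coordinates and takes every value equally often.
- These coordinates split into groups of $w$, matched across the directions, so that each matched family of $L$ groups contains at most one non-dummy coordinate.

A total of $(bP)^{O(R)}$ coordinates suffices. For every $g\in G_{-S}$, spread each matched family over $T_S$ by (II.2). Put the resulting vertex $(v,A,g)$ of direction $k$ on the line
$$\big(o(v),\ A,\ \pi_k(g,(0,\theta_{k,v,A}))\big).$$
The elements $\theta_{k,v,A}\in Z$ are chosen at random and projected to $Z_{-S}$.

Property 3 holds by the choice of the numbers of coordinates. By (V.2) and Lemma IV.1, a border vector has exactly one edge to each line, of mass $(n|T|/d)/(|T_S||T_{-S}|)=n/d$. This is property 2.

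Fix two triples $(j,v,A)$ and $(k,v',A')$. A scalar block of type $S$ gives one $S$-packet. A block of the second kind gives one $\{i,y\}$-packet for each point in the support of $\beta$. These packets have equal masses, and the $T_y$-coordinates of their ends of type $\{i\}$ run through $T_y$ once.

In both cases the label is the projection of $(\theta_{j,v,A}-\theta_{k,v',A'})/(j-k)$. Since $C_4$ is large, we can choose the $\theta$ so that different couples of triples give disjoint preimages in $Z$. All moduli are at most $\max_S|T_S|^{-1}+(2q)^{-1}\le1/q$. This proves property 4.

The second term of (II.3) affects only edges with a dummy end, and these are real. The other values form symmetric multisets by Step 3 and Lemma IV.1. Finally, after summing over the opposite end, masses do not depend on the spreading index $A$. They are also uniform on $T_y$ for blocks of the second kind. This proves property 5. ∎

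## VI. Proof of the Main Result

We start with the system of Proposition V.1 and add systems as orthogonal summands, until every couple of lines from different directions carries exactly one crossing. The designs required by Proposition III.1 exist by (F1). Its lower bound on $m$ holds because $C_2$ is large.

### A. Completing each type

For each type $S$, choose $C_3$ labelled factors outside $S$. Let $\mathcal U_S$ be a coset in $Z_{-S}$ of the product of their label rings. Let $\mathcal R_S$ consist of $\mathcal U_S$ and all labels of $S$-packets. Since $C_4$ is large, a random choice of cosets makes the preimages of the sets $\mathcal R_S$ in $Z$ disjoint.

Choose $E_0=4q^2P^{C_2}$ *shared* labels in $\mathcal U_S$ that are not labels of packets. Choose $\mu_S\in[E_0K/2,E_0K/2+1)$ with $|\mathcal R_S|K-\mu_S\in\mathbb Z$.

Fix a pair and $o,o'\in[b]$. Let $a$ be the average mass of $S$-packets at the $|T_S|^2$ sites over $(o,o')$. Since $a\le P^{C_2}$,
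$$x=(\mu_S-a)/E_0\in(0,K).$$
At each of these sites, put a temporary edge of value $\sqrt x$ on each shared label.

Prescribe the $S$-packets and the temporary edges. By property 5, their values are symmetric and their row and column sums equal $|Y_S|\mu_S$. Since $C_3$ is large, Proposition III.1 applies with $Y_S$, $\mathcal U_S$ and $\mathcal R_S$. Develop the resulting systems and discard the temporary edges.

Every couple of lines whose label projects to an unshared element of $\mathcal R_S$ now carries one crossing. A couple with a shared label carries one edge of value $i\sqrt{K-x}$. Each line has gained
$$|V_{-S}|\,|Y_S|\,(|\mathcal R_S|K-\mu_S)$$
vertices, a multiple of $b|V|$.

### B. Completing the remaining labels

After all types have been treated, every line has the same number $n'$ of vertices, and $b|V|$ divides $n'$. Let $\mathcal R\subset Z$ be the set of labels that do not yet carry crossings, and put $E=|\mathcal R|$.

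The existing edges with labels in $\mathcal R$ are the imaginary edges just described. Their values depend only on the pair, the label and $(o,o')$. They therefore form $\emptyset$-packets with a symmetric multiset of values. We prescribe them, with $Y=[b]$ and $\mathcal U=Z$. Their number and $|Z\setminus\mathcal R|$ are bounded by a power of $P$ that does not depend on $C_4$.

It remains to check the mass condition. Fix a line and another direction. The edges from the line to that direction have total mass $n'$, of which $nr/d$ goes to border vectors. Each label is attained by $b|V|$ lines. So the prescribed edges at our line have mass
$$n'-nr/d-Kb|V|(|Z|-E)=:b|V|\mu.$$
This does not depend on the line or the direction. Hence the matrices of packet masses have row and column sums $b\mu$. Since $Kb|T|+nr/d=n$, we obtain
$$b|V|(EK-\mu)=n-n'.$$
The right side is divisible by $b|V|$, so $EK-\mu$ is an integer.

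Apply Proposition III.1 and develop its systems. Every couple of lines from different directions now carries exactly one crossing, and every line has exactly $n$ vertices.

### C. Proof of Theorem I.1

The direct sum of all our systems has dimension $bn|T|+r=d$. By (F2), there is a real Hadamard matrix of order $n$. Use it, divided by $\sqrt n$, to mix the vertices on every line. Leave the border vectors unchanged. We obtain $L$ orthonormal bases of $\mathbb C^d$.

Take two vectors from different bases.

1. If both come from lines, their inner product is $(\pm z\pm z^\star)/n$, or $\pm z/n$ with $|z|^2=K$. Its squared modulus is $K/n^2=1/d$.
2. If exactly one is a border vector, Proposition V.1 gives squared modulus $(n/d)/n=1/d$.
3. If both are border vectors, Proposition V.1 gives squared modulus $1/d$.

Thus $N(d)\ge L\ge d^{1/(6C_5)}$ for all large $d$. Since $N(d)\ge3$ for every $d\ge2$, decreasing the exponent covers the finitely many remaining dimensions. ∎

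## VII. Examples

**Example VII.1 (a crossing).** Let two lines have two vertices each, with matrix of inner products $\operatorname{diag}(\sqrt x,i\sqrt{K-x})$. Hadamard mixing turns this matrix into
$$\frac12\begin{pmatrix}\sqrt x+i\sqrt{K-x}&\sqrt x-i\sqrt{K-x}\\ \sqrt x-i\sqrt{K-x}&\sqrt x+i\sqrt{K-x}\end{pmatrix}.$$
Every entry has squared modulus $K/4$, whatever the value of $x\in(0,K)$. When the two edges lie in different systems, changing $x$ transfers mass between those systems.

**Example VII.2 (free edges).** To illustrate Step 5 of Proposition III.1, suppose that a slot had three edges. The table shows the partner of each edge.

| | Edge 1 | Edge 2 | Edge 3 |
|---|---|---|---|
| Slot 1 | free | mirror 1 | mirror 1 |
| Slot 2 | mirror 1 | free | mirror 2 |
| Slot 3 | mirror 2 | mirror 2 | free |

The free edges together replace a whole slot, but each star contains only one of them. Assigning arbitrary labels to them therefore costs bounded rank, however large $L$ is.

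## VIII. Conclusion

Every space $\mathbb C^d$ contains a union of polynomially many orthonormal bases with the least possible mutual coherence. The factorization of $d$ can therefore affect only the exponent in the growth of $N(d)$.

We have not computed our exponent, and the proof gives a very small one. The theorem does not improve the known values in small dimensions, and it does not decide whether $N(d)=d+1$ can hold outside prime powers. It would be interesting to find an exponent comparable to those known for Latin squares, and to decide whether $N(d)=d^{1-o(1)}$.
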